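\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{pb}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\til}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}
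\newcommand{\gap}{\operatorname{gap}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title{Closed geodesic planes in degenerate 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30F40, 57K32, 22E40}

\begin{abstract}
We show that a degenerate hyperbolic 3-manifold without cusps that contains infinitely many closed geodesic planes is finitely covered by the infinite cyclic cover of an arithmetic surface bundle. If an incompressible degenerate end has bounded geometry, a single closed plane running out the end already forces it to be periodic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A geodesic plane in a hyperbolic 3-manifold of finite volume is closed or dense, by work of Ratner \cite{Ra} and Shah \cite{Sh}. Reid and McMullen asked whether infinitely many closed planes force arithmeticity. This was answered affirmatively by Margulis--Mohammadi \cite{MM} and Bader--Fisher--Miller--Stover \cite{BFMS}. In infinite volume, the study of planes began with McMullen--Mohammadi--Oh \cite{MMO1,MMO2}. Oh posed the arithmeticity question for convex cocompact manifolds whose convex core has totally geodesic boundary, and Miller \cite{Mi} has recently settled it. He also shows that the answer is negative for general convex cocompact manifolds.

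All these results concern geometrically finite manifolds. Here we treat {\bf degenerate} manifolds $M=\bH^3/\Ga$: the group $\Ga$ is finitely generated, $M$ has infinite volume, and the limit set is all of $\bS^2$. We assume throughout that $\Ga$ has no parabolics.

\begin{pb}\label{pb1}
Which degenerate manifolds contain infinitely many closed geodesic planes?
\end{pb}

Call $M$ a {\bf virtual fiber} if some finite cover of $M$ is the infinite cyclic cover, associated to the fiber, of a closed hyperbolic surface bundle $N$. Call it an {\bf arithmetic virtual fiber} if $N$ is arithmetic. An arithmetic $N$ with one totally geodesic surface has infinitely many, and they give infinitely many closed planes in $M$. There are no other examples.

\begin{theorem}\label{arith} (See Section \ref{arithsec}.)
A degenerate hyperbolic 3-manifold containing infinitely many closed geodesic planes is an arithmetic virtual fiber.
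\end{theorem}

No assumption is made on the injectivity radius, and the ends may be compressible. Miller's proof uses the geodesic boundary twice: Ratner's theorems are applied on it, and doubling along it shows that traces are algebraic. A degenerate manifold has no such boundary, and its traces are usually transcendental.

It turns out that much less than an infinite family of planes is needed for rigidity in a degenerate end. So we also ask:

\begin{pb}\label{pb2}
Which degenerate ends contain an unbounded part of a closed plane?
\end{pb}

Let $S$ be a closed orientable surface of genus at least two. A degenerate manifold with fundamental group $\pi_1(S)$ is called {\bf doubly degenerate}. The main step towards Problem \ref{pb2} is an isolation theorem in the deformation space.

\begin{theorem}\label{isol} (See Section \ref{isolsec}.)
Let $\rho_n:\pi_1(S)\to\PSL_2(\C)$ be discrete faithful representations without parabolics that converge to a doubly degenerate representation $\rho$. Suppose that for each $n$ there is a plane in $\bH^3$ that meets a fixed ball and has closed image in $\bH^3/\rho_n(\pi_1(S))$. Then $\rho_n$ is conjugate to $\rho$ for all large $n$.

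In particular, the doubly degenerate structures on $S\times\R$ that contain a closed plane form a closed, discrete, countable subset of the space of all doubly degenerate structures.
\end{theorem}

An end has {\bf bounded geometry} if the injectivity radius is bounded below on it. Moving the base point out such an end, we obtain:

\begin{theorem}\label{one} (See Section \ref{bddsec}.)
Let $M$ be a hyperbolic 3-manifold with finitely generated fundamental group and no cusps. Let $E$ be an incompressible degenerate end of bounded geometry. If a closed geodesic plane has unbounded intersection with $E$, then $M$ is a virtual fiber, and the plane corresponds to a closed totally geodesic surface in the bundle.
\end{theorem}

In a doubly degenerate manifold every plane runs out both ends. So if one end has bounded geometry and the manifold is not the cyclic cover of a bundle, there is no closed plane at all. There is also a consequence for closed manifolds.

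\begin{cor}\label{bundles}
Given $S$ and $\eps>0$, there are finitely many pseudo-Anosov classes $\phi_1,\dots,\phi_r$ on $S$ with the following property. Suppose that the mapping torus of a pseudo-Anosov class $\phi$ has injectivity radius at least $\eps$ and contains a closed immersed totally geodesic surface. Then a nonzero power of $\phi$ is conjugate to a power of some $\phi_i$.
\end{cor}

Finiteness theorems of this shape are known for arithmetic bundles \cite{BMR,BS,CLM}. In Corollary \ref{bundles} the bundle need not be arithmetic, and the genus of the geodesic surface is unrestricted. We do not know whether Theorem \ref{one} holds in unbounded geometry, where we have only the countability given by Theorem \ref{isol}.

The proofs start from the Cannon--Thurston map. In Section \ref{ctsec} we use its multiple points to show that an orbit of $\Ga$ comes uniformly close to every half-plane. This lets us run a random walk along each plane without leaving a compact part of $M$. In Section \ref{limsec} the walk replaces Ratner's measure classification. Section \ref{supersec} proves a superrigidity statement. As in \cite{MM,BFMS,Mi}, we pass from a limit of closed planes to a boundary map and then to arithmeticity, but we must allow both the Kleinian group and the valued field to vary. Section \ref{isolsec} adds two ingredients: the stabilizer of a closed plane determines the ending laminations, and Breuillard's height gap theorem converts superrigidity into finiteness. Routine estimates for the walk are placed in an Appendix.

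\section{Planes and the multiple limit set}\label{ctsec}

\noindent{\bf Convention:} Kleinian groups are finitely generated, torsion-free and without parabolics, hence word-hyperbolic. Unless stated otherwise, $M=\bH^3/\Ga$ is degenerate and $\rho$ is the inclusion of $\Ga$ in $G=\PSL_2(\C)$. We denote by $\rho_n$ a sequence, possibly constant, of discrete faithful representations converging to $\rho$.

\subsection{The space of planes}
We use the hyperboloid model. Let $\langle\,,\rangle$ be the form of signature $(-,+,+,+)$ on $\R^4$, let $\|\cdot\|$ be the Euclidean norm, and let $o=(1,0,0,0)$. Write $z_p\in\bS^2$ for the endpoint of the ray from $o$ through $p$, and $\hat z=(1,z)$ for $z\in\bS^2$. Let $g\in G$, $d=d(o,go)$ and $w\in\R^4$. The Cartan decomposition gives $\|g\|=e^d$ and
\begin{gather}
\langle w,go\rangle=\tfrac12e^d\langle w,\hat z_{go}\rangle+O(\|w\|),\qquad
g^{-1}w=-\langle w,go\rangle\,\hat z_{g^{-1}o}+O(\|w\|),\label{cartan}\\
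g^{-1}\hat z=\big(e^{-d}+\tfrac12|z-z_{go}|^2\sinh d\big)\,\widehat{g^{-1}z}.\label{buse}
\end{gather}

We identify an oriented plane with its unit normal, so that the space of planes is $\PP=\{P:\langle P,P\rangle=1\}$ and $\sinh d(p,P)=|\langle p,P\rangle|$. If $z\in\partial P$, the planes tangent to $P$ at $z$ form the straight line $P+\R\hat z$. A plane $P$ has closed image in $M$ if and only if $\Ga P$ is locally finite in $\PP$ \cite[Section 2]{MMO2}. We then call $P$ {\bf closed}.

\subsection{Cannon--Thurston maps and ending laminations}
Map a Cayley graph of $\Ga$ to $\bH^3$ by sending $\ga$ to $\ga o$ and edges to geodesic segments. By tameness \cite{Ag,CG} and \cite{Ca1}, each degenerate end has a minimal filling ending lamination.

\begin{theorem}[Mj \cite{Mj}]\label{ct}
For any Kleinian group $\Ga$ without parabolics, this map extends to a continuous map $\hat i$ from the Gromov compactification of the Cayley graph to $\bH^3\cup\bS^2$. Two distinct points of $\partial\Ga$ have the same image if and only if they are joined by a finite chain of lifts of leaves of ending laminations, in which consecutive leaves share an endpoint.
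\end{theorem}

Let $\LL$ be the ending lamination of an end $E$ facing a surface $S$. Lift the inclusion of $S$ to a map $\til S\to\bH^3$ of universal covers, and let $\Ga_E\subset\Ga$ be the corresponding image of $\pi_1(S)$. The leaves of $\til\LL$ give uniform quasigeodesics in $\Ga$. (For compressible $S$ this holds because $\LL$ lies in the Masur domain; see \cite{Ca1,Ot,KS}.) So their endpoints in $\partial\Ga$ vary continuously.

Define $q:\til S\to\bS^2$ by sending each leaf, and each complementary ideal polygon, to the common image of its ideal points. If a point is close to a leaf $\ell$, then the leaf through it, or a side of the polygon containing it, is close to $\ell$. Hence $q$ is continuous and $T_\LL=q(\til S)$ is connected. These sets are the images of the dual trees, and they make up the multiple limit set described in \cite[Section 3]{LM}.

\begin{lemma}\label{round}
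Let $\tau\subset\til S$ be an open geodesic arc that crosses a leaf transversally. Then $q(\tau)$ is not contained in a circle.
\end{lemma}

\begin{proof}
The group $\Ga_E$ is geometrically infinite, so it preserves neither a point nor a circle. If $q$ were constant on a nonempty open set of leaves, then by minimality it would be locally constant on the space of leaves. Then $T_\LL$ would be countable and connected, hence a fixed point of $\Ga_E$. So $q$ takes infinitely many values near each leaf.

Suppose that $q(\tau)$ lies in a circle. Every leaf $\ell$ crosses a translate of $\tau$. So there is a unique circle $C(\ell)$ containing the images of all leaves near $\ell$, and it is locally constant in $\ell$. Two adjacent sides of a complementary polygon are asymptotic, and half-leaves are dense in $\LL$, so these two sides cross a common translate of $\tau$. They therefore have the same circle. Thus $C$ extends to a locally constant equivariant function on $\til S$. Its value is a circle preserved by $\Ga_E$, a contradiction.
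\end{proof}

\begin{prop}\label{half}
If $\Ga$ is degenerate, every geodesic half-plane in $\bH^3$ meets the image of the Cayley graph.
\end{prop}

\begin{proof}
Suppose that a half-plane $Q\subset P$ misses the graph. Choose $z\in\partial P$ and an open neighborhood $U$ of $z$ in $\bH^3\cup\bS^2$ with $U\cap P\subset Q$. Give each vertex in $\hat i^{-1}(U)$ a sign, according to the side of $P$ on which its image lies.

Let $a\in\partial\Ga\cap\hat i^{-1}(U)$. Vertices close enough to $a$ are joined by geodesics inside $\hat i^{-1}(U)$, so they all have the same sign. Call it the sign of $a$. This sign is locally constant, and $\hat i(a)$ lies in the closed disk bounded by $\partial P$ on the corresponding side.

Since the limit set is $\bS^2$, orbit points approach $z$ from both sides of $P$. So $z$ has preimages of both signs. By Theorem \ref{ct}, some leaf has endpoints of opposite signs. The same then holds for all nearby leaves. Their images lie in both closed disks, hence in $\partial P$. This contradicts Lemma \ref{round}.
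\end{proof}

\subsection{Orbit points near a plane}
Fix $R_0$ larger than the length of every edge of the graph, and put
\[
W=\{P\in\PP:d(o,P)<R_0\},\qquad V(P)=\{\ga\in\Ga:\ga^{-1}P\in W\}.
\]
We use the same notation when $\Ga$ acts through $\rho_n$. The set $W$ is open and relatively compact. By Proposition \ref{half}, for the action $\rho$ the set $V(P)o$ accumulates at every point of $\partial P$. The next lemma plays the role of the thick Cantor sets of \cite{MMO2}.

\begin{lemma}\label{isop}
There is a finite symmetric set $F\subset\Ga$ containing $1$ such that, for $\rho$ and for all $\rho_n$ with $n$ large,
\[
|AF\cap V(P)|\geq2|A|\quad\text{for every plane $P$ and every finite }A\subset V(P).
\]
\end{lemma}

\begin{proof}
Put upper half-plane coordinates on $P$. For $\ga\in V(P)$, let $(x_\ga,y_\ga)$ be the projection of $\ga o$ to $P$, and let $I_\ga=[x_\ga-y_\ga,x_\ga+y_\ga]$. For the action $\rho$, there are two elements of $V(P)$ whose intervals are disjoint and lie in the interior of $I_\ga$. Call them children of $\ga$.

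Translate so that $\ga=1$ and $(x_1,y_1)=(0,1)$. The plane and its coordinates then range over a relatively compact set, on whose closure children still exist. Being a pair of children is an open condition on the plane, the coordinates and the representation. So there is a finite symmetric set $F_1\ni1$ such that two children of $\ga$ can always be chosen in $\ga F_1$, for $\rho$ and for $\rho_n$ with $n$ large.

Each $\ga$ now has $2^j$ descendants of generation $j$, all in $\ga F_1^j$. If $\ga'$ is one of them, then $\ga o$ lies within $R_0+1$ of a vertical segment of length $O(j)$ above $(x_{\ga'},y_{\ga'})$. Orbit points are uniformly separated, since a convergent sequence of non-elementary discrete faithful representations is uniformly discrete. So $\ga'$ has at most $Cj$ such ancestors. Take $F=F_1^j$ with $2^j\geq2Cj$.
\end{proof}

\section{Limits of closed planes}\label{limsec}
Let $\OO_n\subset\PP$ be locally finite $\rho_n(\Ga)$-invariant sets, all meeting a fixed compact set. Put
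\[
N_n=|\OO_n\cap W|,\qquad m_n=\frac1{N_n}\sum_{P\in\OO_n}\delta_P .
\]
Each compact subset of $\PP$ is covered by finitely many sets $\rho(\ga)W$, and hence by the corresponding sets $\rho_n(\ga)W$ for large $n$. So $N_n\geq1$ for large $n$, and the $m_n$ are uniformly bounded on compact sets. After passing to a subsequence, they converge to a nonzero $\Ga$-invariant Radon measure $m$.

Changing $R_0$ only rescales $m$. By Lebesgue's differentiation theorem, we may therefore choose $R_0$ so that
\begin{equation}\label{thin}
m\big\{P:\big||\langle P,o\rangle|-\sinh R_0\big|<\eps\big\}=O(\eps).
\end{equation}
In particular $m(W)=1$. The goal of this section is:

\begin{theorem}\label{ac}
If $N_n\to\infty$, then $m$ has a nonzero absolutely continuous part.
\end{theorem}

We assume $N_n\to\infty$ in the rest of this section.

\subsection{A random walk along a plane}
Let $X=W\times F^{\N}$, and let $\nu$ be the product of $m|_W$ with the uniform Bernoulli measure. A point $x=(P,\omega)$, with $\omega=(s_1,s_2,\dots)$, determines a {\bf path} $(\ga_j)$ in $V(P)$ as follows. We put $\ga_0=1$. If $\ga_{j-1}s_j\in V(P)$, the letter $s_j$ is {\bf accepted} and $\ga_j=\ga_{j-1}s_j$. Otherwise $\ga_j=\ga_{j-1}$. Write $d_j=d(o,\ga_jo)$, and let $R$ bound the length of a step. Define
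\[
Tx=(\ga_1^{-1}P,(s_2,s_3,\dots)).
\]

The involution $\iota$ of $W\times F$ that sends $(P,s)$ to $(s^{-1}P,s^{-1})$ if $s^{-1}P\in W$, and fixes it otherwise, preserves the product measure. Hence $T$ preserves $\nu$. The same walk can be defined for $\rho_n$ and $m_n$. The following estimates are deduced from Lemma \ref{isop} in the Appendix.

\begin{lemma}\label{walk}
There are $c,C,r_0>0$ such that the following hold for every $P\in W$, for $\rho$ and for $\rho_n$ with $n$ large.
\begin{enumerate}
\item For all $p\in\bH^3$, we have $\Pr[d(p,\ga_jo)<d(p,o)+cj]\leq Ce^{-cj}$.
\item Almost surely $\ga_jo$ converges to a point $z=z(x)\in\partial P$, and we have $\Pr[|z_{\ga_jo}-z|>Ce^{-cj}]\leq Ce^{-cj}$.
\item For all $z'\in\bS^2$ and $\eps>0$, we have $\Pr[|z-z'|<\eps]\leq C\eps^c$.
\item If $P+w\in\PP$ and $0<\|w\|\leq r_0$, then $\Pr[|\langle w,\hat z\rangle|<\eps\|w\|]\leq C\eps^c$.
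\end{enumerate}
\end{lemma}

\subsection{Pairs of nearby planes}
We first show that $m$ has positive dimension, using a Margulis function as in \cite{EM}.

\begin{lemma}\label{pairs}
There is $c_0>0$ such that, for arbitrarily small $r$, there is a random pair $(P,P+w)$ with both marginals $m|_W$, with $\|w\|\leq2r$, and with $\Pr[\|w\|\geq c_0r]\geq c_0$.
\end{lemma}

\begin{proof}
Work first with $\rho_n$. Let $P\in W$ and $P+w\in\PP$, with $0<\|w\|\leq r_0$. The ratio $\|\ga_j^{-1}w\|/\|w\|$ always lies in $[e^{-Rj},e^{Rj}]$. By \eqref{cartan} and Lemma \ref{walk}, it exceeds $e^{cj/2}$ with probability tending uniformly to one as $j\to\infty$. Fix $j$ so that its logarithm has expectation at least $1$. Then for small $a>0$ its $(-a)$th power has expectation at most some $\kappa<1$.

Let $\Phi(P,P')=\|P-P'\|^{-a}$ if $0<\|P-P'\|\leq1$, and let $\Phi=0$ otherwise. Then
\[
{\mathbb E}\,\Phi(\ga_j^{-1}P,\ga_j^{-1}P')\leq\kappa\,\Phi(P,P')+C\,{\mathbf 1}_{\{\|P-P'\|\leq e^{Rj}\}}.
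\]
The measure $m_n|_W\times m_n$ is stationary for this motion of pairs. The integral of $\Phi$ against it is a finite sum. Integrating the inequality bounds this integral independently of $n$. The diagonal has mass $1/N_n\to0$, so in the limit
\[
(m\times m)\{(P,P')\in W\times W:\|P-P'\|<r\}\leq Cr^a.
\]

Let $\DD_i$ be the partition of $\R^4$ into dyadic cubes of side $2^{-i}$, and let $H$ denote entropy in base $2$ for $m|_W$. The last estimate gives $H(\DD_i)\geq ai-C$. So for each $b\geq1$ there are infinitely many $i$ with $H(\DD_{i+b}|\DD_i)\geq ab/2$. For such an $i$, choose a cube of $\DD_i$ according to $m|_W$, and then choose $P$ and $P+w$ independently in it. If $\|w\|<2^{-i-b}$, knowing $P+w$ leaves at most $3^4$ possibilities for the cube of $\DD_{i+b}$ containing $P$. Therefore
\[
ab/2\leq H(\DD_{i+b}|\DD_i)\leq1+4\log_23+4b\Pr[\|w\|\geq2^{-i-b}].
\]
Fix $b$ large and take $r=2^{-i}$.
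\end{proof}

\subsection{Conditional measures on lines of tangent planes}
Partition $X$ by declaring two points equivalent if they have the same letters $\omega$, the same path, and the same line $P+\R\hat z$. The class of $x=(P,\omega)$ is $\{(P+u\hat z(x),\omega):u\in J(x)\}$ for some set $J(x)\subset\R$. Let $\sigma_x$ be the conditional measure of $\nu$ on this class, regarded as a probability measure in the variable $u$. Define $h_j=h_j(x)$ by
\[
\ga_j^{-1}\hat z(x)=e^{-h_j}\hat z(T^jx).
\]
On each set where $s_1$ and $\ga_1$ are fixed, $T$ is injective, scales $\nu$ by a constant, and preserves equivalence and inequivalence. So the following hold on a conull forward invariant set.
\begin{enumerate}
\item[(C1)] The support of $\sigma_x$ contains $0$.
\item[(C2)] If $y=(P+u\hat z(x),\omega)$ with $u\in J(x)$, then $\sigma_y$ is $\sigma_x$ translated by $-u$.
\item[(C3)] On $J(x)$, the measure $\sigma_x$ is proportional to $\sigma_{T^jx}$ dilated by $e^{h_j}$.
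\end{enumerate}

Put $\gap(P)=\min_{s\in F}\big||\langle P,so\rangle|-\sinh R_0\big|$. A plane at distance less than $e^{-R}\gap(P)$ from $P\in W$ lies in $W$ and accepts the same letters as $P$. For almost every $x$ there is $L$ such that, for all $j\geq0$,
\begin{equation}\label{good}
d_j\geq cj-L,\qquad h_j\geq d_j-\sqrt j-L,\qquad \gap(\ga_j^{-1}P)\geq\frac1{L(1+j)^2}.
\end{equation}
All three follow from the Borel--Cantelli lemma. The first uses Lemma \ref{walk}(1). The second uses \eqref{buse} for $g=\ga_j^{-1}$, together with Lemma \ref{walk}(3) applied at time $j$. The third uses \eqref{thin} and the invariance of $m$ and $\nu$.

Since $\|\ga_j^{-1}\hat z(x)\|=\sqrt2\,e^{-h_j}$, the inequalities \eqref{good} imply that $J(x)$ contains an interval about $0$ whose length depends only on $L$.

\subsection{Drift}
The next argument is modeled on Ratner's shearing of nearby orbits, in the forms used for conditional measures by Lindenstrauss \cite{Li} and Benoist--Quint \cite{BQ}.

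\begin{prop}\label{drift}
The set $A$ of those $x\in X$ for which $\sigma_x$ is absolutely continuous near $0$ has positive measure.
\end{prop}

\begin{proof}
{\bf Changing the beginning of a path:} Fix $t>0$ and let $x=(P,\omega)$ have law $\nu$. Follow its path until the first time $k$ with $d_k\geq t$. From the plane $\ga_k^{-1}P$, run a second path $(\ga'_i)$ with independent letters $\omega'=(s'_i)$. Stop at the first time $l$ at which $d'_l=d(o,\ga'_lo)\geq t$. Put $\ga=\ga_k\ga'_l$ and
\[
x'=\big(\ga^{-1}P,(\bar s'_l,\dots,\bar s'_1,s_{k+1},s_{k+2},\dots)\big),
\]
where $\bar s=s^{-1}$ for an accepted letter and $\bar s=s$ otherwise. The path of $x'$ retraces the second path and then continues along the first, so $T^lx'=T^kx$.

\begin{claim}\label{law}
For measurable $Y\subset X$ we have $\Pr[x'\in Y]\leq C\nu(Y)^{1/2}$, with $C$ independent of $t$.
\end{claim}

\begin{proof}
For fixed integers $k,l$, the same formula for $x'$ defines a map
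\[
\Psi_{k,l}(x,\omega')=\big(x',(\bar s_k,\dots,\bar s_1,s'_{l+1},\dots)\big).
\]
It is composed of copies of $\iota$ and a permutation of the letters, so it preserves measure. Its inverse is $\Psi_{l,k}$. Let $\Omega_{k,l}$ be the event that $d_k$ and $d'_l$ lie in $[t,t+R]$, where the second path starts at time $k$. Then $\Psi_{k,l}$ carries $\Omega_{k,l}$ to $\Omega_{l,k}$. Hence
\[
\Pr[x'\in Y]\leq{\mathbb E}\Big[{\mathbf 1}_Y(x)\sum_{l,k}{\mathbf 1}_{\Omega_{l,k}}\Big].
\]
Apply Lemma \ref{walk}(1) at the first visit of a path to the shell $t\leq d(o,\cdot)\leq t+R$. It shows that the number of visits has uniformly exponential tails. Summing first over $k$ and then using the Cauchy--Schwarz inequality proves the claim.
\end{proof}

\noindent{\bf Choosing a good configuration:} Suppose that $\nu(A)=0$. By Lusin's theorem there is a compact set $\KK\subset X\setminus A$ on which $z(x)$ and $\sigma_x$ are continuous, (C1)--(C3) hold, and \eqref{good} holds with a fixed $L$. We take $\nu(\KK)$ so close to $1$ that, for every $t$, both $x$ and $x'$ lie in $\KK$ with probability at least $1-c_0/4$.

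Fix a small $\delta>0$. Take $r$ and $(P,P+w)$ from Lemma \ref{pairs}, and define $t$ by $re^{2t}=\delta$. Put $x=(P,\omega)$ and $y=(P+w,\omega)$. Construct $x'$ and $y'$ using the same $\omega'$. There is a constant $B$, depending on $c_0$ but not on $\KK$, $\delta$ or $r$, such that for small $r$ the following hold for $x$ outside an event of probability $c_0/4$:
\begin{enumerate}
\item[(a)] $|\langle w,\hat z(x)\rangle|\geq\|w\|/B$;
\item[(b)] seen from $\ga_ko$, the points $o$, $z(x)$ and $\ga o$ make pairwise angles at least $1/B$;
\item[(c)] $d'_i\leq t+B-c(l-i)$ for $0\leq i\leq l$.
\end{enumerate}
Indeed, (a) is Lemma \ref{walk}(4), and (b) follows from parts (2) and (3) applied at time $k$. For (c), let $b\geq0$ be an integer. By part (1), the second path needs more than $(b+B/2)/c$ steps to get from distance $t-b$ to distance $t$ with probability $O(e^{-b-B/2})$. Now sum over $b$.

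So for each small admissible $r$ we can fix an outcome in which (a)--(c) hold, $\|w\|\geq c_0r$, and $x,y,x',y'\in\KK$.

\medskip
\noindent{\bf The two planes follow the same paths:} Let $j_1$ be the first time at which $d_{j_1}(x)\geq3t/2$. By \eqref{good}, $j_1=O(t)$. For $j\leq j_1$ we have $\|\ga_j^{-1}w\|=O(e^{-t/2})$, which is far smaller than $\gap(\ga_j^{-1}P)$ when $r$ is small. So the paths of $x$ and $y$ agree up to time $j_1$. By \eqref{buse} and \eqref{good}, both $z(x)$ and $z(y)$ lie within $e^{-3t/2+O(\sqrt t)}$ of $z_{\ga_{j_1}o}$. Thus
\begin{equation}\label{close}
|z(x)-z(y)|=o(e^{-t})\qquad(r\to0).
\end{equation}

At step $i$ of the second path, (c) shows that the two planes differ by a vector of norm $O(re^{t+d'_i})=O(\delta e^{-c(l-i)})$. The first of them is the plane reached by $x'$ at time $l-i$, so its gap is at least $1/(L(1+l-i)^2)$. If $\delta$ is small in terms of $L$ and $B$, the second paths therefore agree as well. Hence $x'$ and $y'$ have the same letters, and their planes differ by $\ga^{-1}w$.

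\medskip
\noindent{\bf The estimates:} Write $\ga^{-1}\hat z(x)=\lambda\hat z(x')$ and $\ga^{-1}\hat z(y)=\til\lambda\hat z(y')$. By (b),
\[
d(o,\ga o)=2t+O(1),\qquad \log\lambda=h_l(x')-h_k(x)=O(1).
\]
Formula \eqref{buse} then gives $|z(x)-z_{\ga o}|=O(e^{-t})$ and $|z(x')-z_{\ga^{-1}o}|=O(e^{-t})$. Together with \eqref{close}, it also gives $\til\lambda-\lambda\to0$. By \eqref{cartan} and (a),
\[
\ga^{-1}w=u\hat z(x')+o(1),\qquad \delta/C\leq|u|\leq C\delta .
\]
By (C3) there is an open interval $I$ centered at $0$, independent of $\delta$ and $r$, on which $\sigma_{x'}$ is proportional to $\sigma_x$ dilated by $\lambda$. Likewise $\sigma_{y'}$ is proportional on $I$ to $\sigma_y$ dilated by $\til\lambda$.

Let $r\to0$ along a subsequence. Then $x$ and $y$ converge to one point of $\KK$, while $x'$ and $y'$ converge to points $x_\delta,y_\delta\in\KK$. By continuity and (C1), $\sigma_{x_\delta}$ and $\sigma_{y_\delta}$ are proportional on $I$. The points $x_\delta$ and $y_\delta$ have the same letters, and their planes differ by $u_\delta\hat z(x_\delta)$ with $0<|u_\delta|\leq C\delta$. By (C2), $\sigma_{x_\delta}$ is proportional on $I$ to its translate by $-u_\delta$.

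Finally let $\delta\to0$, with $x_\delta\to x_*\in\KK$. Any small $v$ is a limit of integer multiples of the $u_\delta$. Hence $\sigma_{x_*}(Y+v)=\kappa(v)\sigma_{x_*}(Y)$ for all $Y\subset\frac12I$, where $\kappa(v)>0$ by (C1). Integrating over $v$ shows that $\sigma_{x_*}$ is absolutely continuous on $\frac12I$. This contradicts $\KK\cap A=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
By (C3), $A$ is $T$-invariant up to a null set. Let $f(P)$ be the probability of $A$ given $P$. Then $f(\ga_j^{-1}P)$ is a bounded stationary martingale converging to ${\mathbf 1}_A$, so it is constant in $j$. Therefore $A=A_0\times F^\N$ up to a null set, with $m(A_0)>0$. For almost every $\omega$, the measure $m|_{A_0}$ is thus an integral of absolutely continuous measures on the lines $P+\R\hat z(P,\omega)$.

Choose three typical sequences $\omega$. By Lemma \ref{walk}(3), at almost every $P$ they give three distinct points of $\partial P$, hence three linearly independent directions. Restrict to a subset of positive measure that lies in one chart and on which these directions lie in three narrow independent cones. We now apply a theorem of De Philippis--Rindler \cite{DR}, in the form \cite[Lemma 3.2]{DMR}: a Radon measure on $\R^3$ is absolutely continuous if it admits three decompositions into absolutely continuous measures on curves, with directions in independent cones.
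\end{proof}

\section{Superrigidity}\label{supersec}
We keep $\rho_n$, $\OO_n$ and $m$, and assume $N_n\to\infty$. Lift the representations to $\SL_2(\C)$, passing to a subsequence so that the lifts converge.

\begin{defn}
A pair of representations $\alpha,\beta:\Ga\to\SL_2(K)$ over a field $K$ is {\bf compatible} with $\OO_n$ if there are nonzero linear forms $\ell_P$ on $K^2\otimes K^2$, for $P\in\OO_n$, such that
\[
\ell_{\rho_n(\ga)P}=\ell_P\circ(\alpha(\ga)\otimes\beta(\ga))^{-1}.
\]
\end{defn}

The pair $(\rho_n,\bar\rho_n)$ is compatible, because $\R^4$ can be identified with the space of Hermitian forms on $\C^2$. Fix non-commuting elements $f_1,f_2\in\Ga$, and an element $f_3$ with $\tr^2f_3\notin\R$. Put
\[
\Theta(\alpha,\beta)=\big(\tr\alpha([f_1^2,f_2^2])-2\big)\big(\tr\beta([f_1^2,f_2^2])-2\big)\big(\tr^2\alpha(f_3)-\tr^2\beta(f_3)\big).
\]
Then $\Theta(\rho,\bar\rho)\neq0$. If $\Theta(\alpha,\beta)\neq0$, then $\alpha$ and $\beta$ are not conjugate in $\PGL_2$, and neither preserves a set of one or two points in $\bP^1$.

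Let $K_n$ be algebraically closed fields with absolute values, and fix a non-principal ultrafilter. The {\bf ultralimit} $\kk$ of the $K_n$ is the ring of bounded sequences modulo those tending to $0$ along the ultrafilter. It is a complete, algebraically closed valued field. By Ostrowski's theorem it is either non-archimedean or $\C$.

\begin{prop}\label{super}
Let $(\alpha_n,\beta_n)$ be pairs over $K_n$, compatible with $\OO_n$, such that $\alpha_n(\ga)$ and $\beta_n(\ga)$ are bounded in $n$ for each $\ga$. Let $\alpha,\beta:\Ga\to\SL_2(\kk)$ be their ultralimits. Suppose that $\Theta(\alpha,\beta)\neq0$ and that $\alpha$ or $\beta$ has unbounded image. Then $\kk=\C$, and each of $\alpha,\beta$ is conjugate in $\PSL_2(\C)$ to $\rho$ or to $\bar\rho$.
\end{prop}

For the proof, replace $\kk$ by the closure of a countable algebraically closed subfield $\kk_0$ containing the entries of $\alpha$ and $\beta$. Thus $\kk$ is separable. We use maximum norms, and we measure the distance between two points of $\bP^1(\kk)$ by $|e\wedge e'|$, where $e,e'$ are unit vectors representing them.

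\subsection{Recurrence and boundary maps}
By tameness and \cite{Ca1}, the geodesic flow of $M$ is ergodic. Hence the frame flow on $\Ga\backslash G$ is conservative, and Brownian motion on $M$ is recurrent \cite{Su}.

\begin{lemma}\label{tangent}
Let $\varphi$ be a Lebesgue measurable map from $\PP$ to a separable metric space $Y$. Let $\psi:Y\times Y\to[0,1]$ be continuous and zero on the diagonal. Suppose that $\psi(\varphi(P),\varphi(P'))$ is invariant under the diagonal action of $\Ga$. Then it vanishes for almost every pair of tangent planes $P$, $P'=P+u\hat z$.
\end{lemma}

\begin{proof}
Fix $P_0$ and $z_0\in\partial P_0$. Write the frame flow as $g\mapsto ga_t$, with $a_tP_0=P_0$ and $a_t\hat z_0=e^{-t}\hat z_0$. The function
\[
f(g)=\int_{-1}^1\psi\big(\varphi(gP_0),\varphi(gP_0+ug\hat z_0)\big)\,du
\]
descends to $\Ga\backslash G$. By the density theorem on lines, $f(ga_t)\to0$ as $t\to\infty$ for almost every $g$. Poincar\'e recurrence gives $f=0$ almost everywhere.
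\end{proof}

Apply this to the indicator function of an invariant subset of $\PP$. Its lift to $G$ is right invariant under the stabilizer $\PSL_2(\R)$ of $P_0$, and under a one-parameter subgroup not contained in it. These generate $G$. So $\Ga$ acts ergodically on $\PP$, and the absolutely continuous part of $m$ is a positive multiple of Haar measure.

\begin{lemma}\label{bdry}
Suppose that $\alpha$ is unbounded and preserves no set of one or two points. Then there is a measurable equivariant map $\xi_\alpha:\bS^2\to\bP^1(\kk)$ whose fibers are null. For almost every $z$ it has the following property. If $\ga_jo\to z$ within a bounded distance of $[o,z)$, then $\|\alpha(\ga_j)^{-1}e\|\to\infty$ for every vector $e$ outside the line $\xi_\alpha(z)$.
\end{lemma}

\begin{proof}
The group $\SL_2(\kk)$ acts on $\bH^3$ or on a separable $\R$-tree, with Gromov boundary $\bP^1(\kk)$. Our assumptions say that $\alpha(\Ga)$ is non-elementary. Since $M$ is recurrent, Lyons--Sullivan discretization \cite{LS,BP} gives a probability measure of full support on $\Ga$ whose Poisson boundary is $\bS^2$ with Lebesgue measure. By \cite{MT}, a non-elementary random walk on a separable hyperbolic space converges to the boundary, with non-atomic hitting measure. No moment condition is needed. This gives $\xi_\alpha$.

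By Fatou's theorem, for almost every $z$ and any $\ga_j$ as in the statement, the maps $\alpha(\ga_j)\xi_\alpha$ converge in measure to the constant $\xi_\alpha(z)$. So there are unit vectors $v_j,v'_j$, with $|v_j\wedge v'_j|$ bounded below, whose images under $\alpha(\ga_j)$ converge projectively to $\xi_\alpha(z)$. Since the determinant is $1$, the longer of the two images, say $\alpha(\ga_j)v_j$, has norm tending to infinity. Then $|\alpha(\ga_j)^{-1}e\wedge v_j|=|e\wedge\alpha(\ga_j)v_j|\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{super}}
We lift $m$ to a bundle with compact fibers, as in \cite{BFMS}, and then study the boundary maps on circles, as in \cite{MM}. Since $\kk$ need not be locally compact, we use seminorms in place of a projective space.

\medskip
\noindent{\bf An invariant measure:} Let $Z$ be the space of seminorms on $\kk^2\otimes\kk^2$ whose maximum on the standard basis is $1$. It is compact and metrizable for pointwise convergence. The group $\Ga$ acts on it through $\alpha\otimes\beta$, followed by rescaling.

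Represent each $v\in\kk_0^2\otimes\kk_0^2$ by a sequence $(v_n)$. Lift $m_n$ by attaching to each $P\in\OO_n$ the function $v\mapsto|\ell_P(v_n)|/\|\ell_P\|$, where $\|\ell_P\|$ is the maximum of $|\ell_P|$ on the standard basis. This function is a point of a fixed countable product of compact intervals. Each instance of the seminorm axioms and of equivariance holds up to an error that tends to $0$ along the ultrafilter, uniformly in $P$. So the lifted measures converge along the ultrafilter to a $\Ga$-invariant measure on $\PP\times Z$ projecting to $m$.

Discard its part over an invariant Lebesgue null set carrying the singular part of $m$. By Theorem \ref{ac}, what remains is an invariant measure $\hat m$ projecting to a positive multiple of Haar measure. It induces an $a_t$-invariant Radon measure on $\Ga\backslash(G\times Z)$. This flow is conservative, because almost every orbit returns to a compact set at arbitrarily large times.

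\medskip
\noindent{\bf Restricting to circles:} Suppose first that both $\alpha$ and $\beta$ are unbounded. For $\nn\in Z$, let $\nn(z)$ be the value of $\nn$ on a unit vector of $\xi_\alpha(z)\otimes\xi_\beta(z)$.

\begin{claim}
For $\hat m$-almost every $(P,\nn)$, we have $\nn(z)=0$ for almost every $z\in\partial P$.
\end{claim}

\begin{proof}
Otherwise $\nn(z^+)\nn(z^-)\neq0$ for a set of $(g,\nn)$ of positive measure, where $z^\pm$ are the endpoints of the geodesic $ga_t$. Take a typical such point. Recurrence gives $t_j\to\infty$ and $\ga_j\in\Ga$ such that $\ga_j^{-1}ga_{t_j}$ is bounded and the following quantities are bounded below at $\ga_j^{-1}(ga_{t_j},\nn)$: the number $\nn(z^-)$, the distance from $\xi_\alpha(z^+)$ to $\xi_\alpha(z^-)$, and the corresponding distance for $\beta$.

Let $e^\pm$ be unit vectors in $\xi_\alpha(z^\pm)$. Lemma \ref{bdry} gives $\|\alpha(\ga_j)^{-1}e^-\|\to\infty$. Since $|e^+\wedge e^-|$ is preserved, $\|\alpha(\ga_j)^{-1}e^+\|\to0$. The same holds for $\beta$. So the ratio $\nn(z^+)/\nn(z^-)$ at $\ga_j^{-1}(ga_{t_j},\nn)$ tends to infinity. But its numerator is bounded above and its denominator is bounded below.
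\end{proof}

If one representation were bounded, say $\beta$, the same proof would apply with $\nn(z)$ the supremum of $\nn$ over unit vectors in $\xi_\alpha(z)\otimes\kk^2$. It would give $\nn=0$, which is absurd. So both are unbounded.

For almost every $P$, the lines $\xi_\alpha(z)\otimes\xi_\beta(z)$, with $z$ in a conull subset of $\partial P$, therefore lie in the kernel of a nonzero bilinear form. By Fubini's theorem, $\xi_\alpha$ and $\xi_\beta$ have null fibers on almost every circle, so this form is nondegenerate. Thus there is a unique $g_P\in\PGL_2(\kk)$ such that
\[
\xi_\beta=g_P\,\xi_\alpha\quad\text{almost everywhere on }\partial P .
\]
It is measurable in $P$, and $g_{\ga P}=\beta(\ga)g_P\alpha(\ga)^{-1}$. By Lemma \ref{tangent}, the element $g_P^{-1}g_{P'}$ satisfies $\tr^2=4\det$ for almost every pair of tangent planes.

\medskip
\noindent{\bf The boundary maps are M\"obius:} Fix a typical $z$. Choose coordinates in which $z$, $\xi_\alpha(z)$ and $\xi_\beta(z)$ are all $\infty$, and put $\Xi=(\xi_\alpha,\xi_\beta):\C\to\kk^2$. For almost every $P$ through $z$, the map $g_P$ is affine. So, up to null sets, $\Xi$ sends almost every real line into an affine line of $\kk^2$. The trace identity says that the slope of the image depends only on the direction of the real line.

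If the slope were a constant $\kappa$, then $\xi_\beta-\kappa\xi_\alpha$ would be constant. By equivariance $\alpha$ and $\beta$ would be conjugate, contrary to $\Theta\neq0$. So the slopes in the directions $u,u'\in\C$ differ for a set of pairs $(u,u')$ of positive measure. For almost every such pair,
\[
\Xi(\zeta+u+u')-\Xi(\zeta+u)-\Xi(\zeta+u')+\Xi(\zeta)=0\quad\text{for almost every }\zeta,
\]
because the left side lies on two lines through $0$ with different slopes. For fixed $u'$, the set of $u$ satisfying this identity is a subgroup of $\C$, and symmetrically. A subgroup of positive measure is all of $\C$, so the identity holds for all $u,u'$.

Hence $\Xi$ is almost everywhere a constant plus a measurable homomorphism $\C\to\kk^2$, and such a homomorphism is continuous. Since $\Xi$ is not constant, $\kk$ is not totally disconnected. Thus $\kk=\C$ and $\xi_\alpha$ is real affine.

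In particular the ratio $(\bar\partial\xi_\alpha:\partial\xi_\alpha)$ is constant in the coordinate $\zeta$. Using a second typical point $\zeta_0$, it is also constant in the coordinate $1/(\zeta-\zeta_0)$. This forces one of the two derivatives to vanish. So $\xi_\alpha$ is M\"obius or anti-M\"obius, and it conjugates $\rho$ to $\alpha$. The same holds for $\beta$. \qed

\subsection{Proof of Theorem \ref{arith}}\label{arithsec}
Take $\rho_n=\rho$, and let $\OO_n$ be a union of $n$ distinct closed orbits. Each orbit meets $W$, so $N_n\geq n$. Proposition \ref{super} applies to the constant pair $(\rho,\bar\rho)$ and to any absolute value on the abstract field $\C$.

If some trace were not an algebraic integer, it would have modulus greater than $1$ for some non-archimedean absolute value on $\C$. Then $\rho$ would be unbounded, contradicting the proposition. So all traces are algebraic integers, and $\Q(\tr^2\ga:\ga\in\Ga)$ is a non-real number field.

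Let $\sigma$ be an embedding of this field in $\C$ other than the identity and complex conjugation. Extend it to an automorphism of $\C$ and use the absolute value $|\sigma(\cdot)|$. The proposition shows that $\sigma(\Ga)$ is bounded, hence conjugate into ${\rm SU}(2)$. So the invariant trace field has exactly one complex place, and the invariant quaternion algebra is ramified at every real place. As in the proof of \cite[Theorem 8.3.2]{MR}, the finite index subgroup of $\Ga$ generated by squares lies in the norm one group of an order in this algebra. That group is an arithmetic lattice.

By tameness and the covering theorem \cite{Ca2}, a finitely generated, geometrically infinite subgroup of a lattice is virtually the fiber group of a finite cover. The fiber is closed because $\Ga$ has no parabolics. \qed

\section{Isolation in the deformation space}\label{isolsec}

\subsection{Stabilizers and ending laminations}
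For a subgroup $\Delta$ of $\Ga=\pi_1(S)$, let $\Lambda_\Delta$ be its limit set in the circle $\partial\Ga$. Recall that leaves of distinct minimal laminations never share an endpoint.

\begin{lemma}\label{stab}
Let $\Ga\cong\pi_1(S)$ be a Kleinian group that preserves no circle. Let $P$ be a plane with $\Ga P$ locally finite, and let $\Delta$ be its stabilizer. Let $\LL$ be a minimal filling lamination on $S$.
\begin{enumerate}
\item If $\Lambda_\Delta$ contains an endpoint of a leaf of $\til\LL$, then $\LL$ is an ending lamination of $\Ga$.
\item If $\Ga$ is doubly degenerate, then $\hat i(\Lambda_\Delta)=\partial P$, and the converse of (1) holds.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(a',a)$ be a leaf with $a\in\Lambda_\Delta$, so that $\hat i(a)\in\partial P$. Let $(\ga_j)$ be a path in the Cayley graph that follows this leaf towards $a$. Suppose that $\LL$ is not an ending lamination. By Theorem \ref{ct}, the two endpoints of each of its leaves have distinct images. The leaves $\ga_j^{-1}(a',a)$ lie in a compact set of leaves, so these images are uniformly separated. Hence $\ga_jo$ stays within a bounded distance of the geodesic $(\hat i(a'),\hat i(a))$. It converges to $\hat i(a)$, so it stays within a bounded distance of $P$.

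By local finiteness, the planes $\ga_j^{-1}P$ take finitely many values. So $\ga_j=\delta_je_j$, with $\delta_j\in\Delta$ and $e_j$ in a finite set. The elements $\delta_j^{-1}\delta_{j+1}$ also lie in a finite set. Thus $a$ is a limit point of a finitely generated subgroup $\Delta_1\subset\Delta$. This subgroup has infinite index in $\Ga$, since it preserves a circle.

We finish as in \cite{SS}. By \cite{Sc}, the convex core of $\til S/\Delta_1$ embeds in a finite cover of $S$ as a proper subsurface or a closed geodesic. Our half-leaf accumulates only inside this core. But the lift of $\LL$ to the cover is minimal and filling, a contradiction.

(2) Since $\Ga P\cap W$ is finite, $V(P)$ is a finite union of cosets $\Delta e$. By Proposition \ref{half}, $\Delta o$ accumulates on all of $\partial P$, so $\hat i(\Lambda_\Delta)=\partial P$. Let $\LL$ be an ending lamination. The set $T_\LL$ is connected, and it is dense in $\bS^2$ because it is $\Ga$-invariant. So it meets $\partial P$, at a point $\hat i(a)$ with $a\in\Lambda_\Delta$. By Theorem \ref{ct}, $a$ is an endpoint of a leaf of $\til\LL$.
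\end{proof}

We now prove Theorem \ref{isol}. Suppose that, along a subsequence, no $\rho_n$ is conjugate to $\rho$. Lift to $\SL_2(\C)$ and conjugate by a convergent sequence, so that $\rho_n(f_1)$ is diagonal and $\rho_n(f_2)$ has upper right entry $1$. Let $P_n$ be the given planes, and put $\OO_n=\rho_n(\Ga)P_n$. After passing to a subsequence, $P_n$ converges to a plane $P$, and $N_n$ is either bounded or tends to infinity.

\subsection{Boundedly many sheets}
If $N_n$ is bounded, then $\OO_n$ has boundedly many points in each compact set. It follows that $\Ga P$ is locally finite. Let $\Delta$ be the stabilizer of $P$, and let $N$ bound the number of points of $\OO_n$ in the unit ball about $P$.

For $\delta\in\Delta$, the planes $\rho_n(\delta^i)P_n$ with $0\leq i\leq N$ all converge to $P$, so two of them coincide for large $n$. Hence $\rho_n(\delta^{N!})P_n=P_n$ for all $n$ beyond a threshold depending on $\delta$. These are polynomial equations in the real coordinates of the representation and the plane. By Hilbert's basis theorem, finitely many of them imply the rest. So for large $n$ the stabilizer $\Delta_n\subset\Ga$ of $P_n$ contains the group generated by all the $\delta^{N!}$.

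That group is an infinite normal subgroup of the non-elementary group $\Delta$, so it has the same limit set. Thus $\Lambda_\Delta\subset\Lambda_{\Delta_n}$. By Lemma \ref{stab}, both ending laminations of $\rho$ are ending laminations of $\rho_n$. By the Ending Lamination Theorem \cite{BCM}, $\rho_n$ is conjugate to $\rho$ or to $\bar\rho$. The second alternative is excluded for large $n$, since $\tr^2\rho(f_3)\notin\R$. This is a contradiction.

\subsection{Unboundedly many sheets}
Now suppose that $N_n\to\infty$. Let $h$ denote the absolute logarithmic Weil height.

\begin{theorem}[Breuillard \cite{Br}]\label{gap}
There are $b\in\N$ and $\eps_0>0$ with the following property. If a finite set $\Sigma\subset\SL_2(\bar\Q)$ contains $1$ and generates a group that is not virtually solvable, then some element of $\Sigma^b$ has an eigenvalue of height greater than $\eps_0$.
\end{theorem}

\noindent{\bf Specialization:} An irreducible representation is determined up to conjugacy by finitely many traces. So, along a subsequence, there is $f_0\in\Ga$ with $\tr^2\rho_n(f_0)\neq\chi$, where $\chi=\tr^2\rho(f_0)$.

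The entries of $\rho_n$ and $\bar\rho_n$, together with the coefficients of $\ell_{P_n}$, generate a finitely generated $\Q$-algebra. Its inclusion in $\C$ can be approximated by homomorphisms to $\bar\Q$, because algebraic points are dense in any variety defined over $\Q$. We obtain pairs $(\alpha_n,\beta_n)$ over $\bar\Q$, compatible with $\OO_n$, that converge to $(\rho,\bar\rho)$ and satisfy
\[
\Theta_n:=\Theta(\alpha_n,\beta_n)\neq0,\qquad \chi_n:=\tr^2\alpha_n(f_0)\neq\chi .
\]

Fix a finite symmetric generating set $\Sigma$ of $\Ga$ containing $1,f_1,f_2$, and take $b\geq3$ in Theorem \ref{gap}. Work in a number field containing the entries of $\alpha_n,\beta_n$ and their eigenvalues on $\Sigma^b$. Give its places $v$ the usual weights $w_v$ (local degree divided by global degree), and define:
\begin{itemize}
\item $D_v$ is $\log^+$ of the largest $v$-adic modulus of an entry of $\alpha_n(\Sigma)\cup\beta_n(\Sigma)$, increased by $1$ if $v$ is archimedean;
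\item $E_v$ is the sum, over $\ga\in\Sigma^b$, of the logarithms of the $v$-adic spectral radii of $\alpha_n(\ga)$ and $\beta_n(\ga)$.
\end{itemize}
Put $D=\sum w_vD_v$ and $E=\sum w_vE_v$. With constants independent of $n$,
\begin{equation}\label{hts}
E_v\leq CD_v,\qquad\log|\Theta_n|_v\leq CD_v,\qquad E\geq\eps_0,\qquad D\leq CE .
\end{equation}
The first two are immediate. The third is Theorem \ref{gap}, since $\alpha_n(\Ga)$ contains a Schottky group for large $n$. For the fourth we use the normalization of $f_1$ and $f_2$. The traces of $\ga$ and $f_1\ga$ determine the diagonal entries of $\ga$, and the diagonal entries of $f_2\ga$ then determine the other two. So the entries on $\Sigma$ are fixed rational functions of the eigenvalues on $\Sigma^3$. This gives $D\leq C(1+E)$, which suffices because $E\geq\eps_0$.

\begin{claim}\label{places}
There is $C_0$ such that, for every $\eta>0$ and all large $n$, each place $v$ satisfies one of the following:
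\begin{enumerate}
\item[(i)] $\log|\Theta_n|_v\leq-D_v/\eta$;
\item[(ii)] $E_v\leq\eta D_v$;
\item[(iii)] $v$ is archimedean, $E_v\leq C_0$, and the corresponding conjugates of $\chi_n$ lie within $\eta$ of $\chi$ or $\bar\chi$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $C_0$ exceed the value of $E_v$ for $(\rho,\bar\rho)$ and the usual absolute value. Suppose that for infinitely many $n$ some place $v$ violates all three conditions. Then $D_v>0$. Extend $v$ to $\bar\Q$, and use the absolute value $|\cdot|_v^{1/D_v}$. For it, $\alpha_n$ and $\beta_n$ are uniformly bounded on $\Sigma$.

In the ultralimit, the failure of (i) gives $\Theta(\alpha,\beta)\neq0$. The failure of (ii) gives an eigenvalue of modulus greater than $1$. By Proposition \ref{super} the ultralimit is archimedean. So, along the ultrafilter, $v$ is archimedean and $D_v$ is bounded. Moreover the corresponding Galois conjugates of $\alpha_n$ and $\beta_n$ converge to conjugates of $\rho$ or $\bar\rho$ in $\PSL_2(\C)$. Then (iii) holds along the ultrafilter, a contradiction.
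\end{proof}

\noindent{\bf The product formula:} By the product formula for $\Theta_n$ and \eqref{hts}, the places of type (i) contribute at most $C\eta D$ to $D$. Let $\mu$ be the total weight of the places of type (iii). Then
\[
E\leq C\eta D+C_0\mu\leq C'\eta E+C_0\mu .
\]
For small $\eta$ this gives $\eps_0\leq E\leq2C_0\mu\leq2C_0$. So $h(\chi_n)\leq C_1$ and $\mu\geq\mu_0>0$, with $C_1$ and $\mu_0$ independent of $\eta$.

The numbers $\chi_n$ converge to $\chi$ and differ from it. By Northcott's theorem, the degree $d$ of $\chi_n$ tends to infinity. Among the conjugates of $\chi_n$, some number $p\geq\mu_0d/2$ lie in a single disk of radius $\eta$. The discriminant of the minimal polynomial is a nonzero integer. Bound the difference of two roots $\zeta,\zeta'$ by $2\eta$ if both lie in that disk, and by $2\max(1,|\zeta|)\max(1,|\zeta'|)$ otherwise. We get
\[
0\leq2d^2h(\chi_n)+d^2\log2+p(p-1)\log\eta .
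\]
Letting $n\to\infty$ gives $\frac14\mu_0^2\log(1/\eta)\leq2C_1+\log2$. This is false for small $\eta$, and the first statement of Theorem \ref{isol} follows.

For the second statement, suppose that the $\rho_n$ are doubly degenerate. Then every plane meets the image of the Cayley graph under $\rho_n$, so for large $n$ it has a translate in $W$. By the first statement, the structures containing a closed plane have no accumulation point among doubly degenerate structures. \qed

\section{Bounded geometry and surface bundles}\label{bddsec}
We need the following form of Thurston's compactness theorem; compare \cite[Chapter 4]{Mc}.

\begin{lemma}\label{cpt}
Let $M_n$ be hyperbolic 3-manifolds without cusps, homotopy equivalent to $S$. Let $p_n\in M_n$. Suppose that the ball of radius $n$ about $p_n$ lies in the convex core, and that the injectivity radius is at least $\eps$ on it. Then, for suitable markings and with $o$ projecting to $p_n$, a subsequence of the holonomy representations converges to a doubly degenerate one.
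\end{lemma}

\begin{proof}
By the filling theorem \cite{Ca2}, every point of the convex core is within a bounded distance of a surface of curvature at most $-1$ whose map to $M_n$ is a $1$-Lipschitz homotopy equivalence. In particular the injectivity radius is uniformly bounded above on the core. The surface near $p_n$ has bounded area and lies in the thick part, so it has bounded diameter and carries a marking by loops of bounded length. Hence a subsequence of the representations converges, and the limit is discrete and faithful.

A parabolic in the limit would give very short loops at a bounded distance from $p_n$, so there is none. If the limit had a nonempty domain of discontinuity, the convergence would be strong by \cite{AC}. There would then be points of very large injectivity radius at a bounded distance from $p_n$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
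Let $E$ face the surface $S$, and let $M_S$ be the cover of $M$ corresponding to $\pi_1(S)$. The end $E$ lifts homeomorphically to $M_S$, and every lift of the given plane is closed in $M_S$. Choose points $p_n$ on the plane that exit $E$. Lemma \ref{cpt} gives holonomies $\rho_n$ of $(M_S,p_n)$ converging to a doubly degenerate $\rho$. Each $\rho_n$ has a closed plane through $o$.

By Theorem \ref{isol}, $\rho_n=g_n\rho g_n^{-1}$ for large $n$. The $g_n$ are bounded, since $\rho_n\to\rho$. So $M_S$ is doubly degenerate and has isometries carrying the points $p_n$ into a fixed compact set. Its isometry group is therefore infinite, and it is discrete. Choose an isometry $\phi$ that preserves the orientation and both ends, and moves a level surface off itself. Then $N=M_S/\langle\phi\rangle$ is a closed manifold fibering over the circle with fiber $S$. Since $M$ has infinite volume, the covering theorem \cite{Ca2} shows that $M_S\to M$ is finite. Thus $M$ is a virtual fiber.

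It remains to show that a closed plane in $M_S$ has closed image in $N$. This is clear if it has finitely many $\phi$-translates. Otherwise, by Theorem \ref{arith}, a finite index subgroup of $\pi_1(S)$ is the fiber group of an arithmetic bundle $N'$. Its normalizer in $G$ is discrete and virtually contains both $\pi_1(N)$ and $\pi_1(N')$. So $N$ is arithmetic. The stabilizer of the plane is non-elementary by Lemma \ref{stab}(2). In an arithmetic lattice, a non-elementary plane stabilizer is a Fuchsian lattice \cite[Theorem 9.5.2]{MR}, so the image is a closed surface.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bundles}]
The cyclic cover of such a mapping torus is doubly degenerate, has injectivity radius at least $\eps$, and contains a closed plane. Put the base point on this plane. By Lemma \ref{cpt} and Theorem \ref{isol}, any sequence of these covers has a subsequence of mutually isometric ones. So there are finitely many isometry types. Two monodromies with the same cover generate finite index subgroups of its isometry group, and hence have a common power up to conjugacy.
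\end{proof}

\begin{thebibliography}{MMO2}

\bibitem[Ag]{Ag} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[AC]{AC} J. Anderson and R. Canary, \emph{Cores of hyperbolic 3-manifolds and limits of Kleinian groups}, Amer. J. Math. 118 (1996).

\bibitem[BFMS]{BFMS} U. Bader, D. Fisher, N. Miller and M. Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).

\bibitem[BP]{BP} W. Ballmann and P. Polymerakis, \emph{Equivariant discretizations of diffusions, random walks, and harmonic functions}, arXiv:1906.11716.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem[BS]{BS} I. Biringer and J. Souto, \emph{A finiteness theorem for hyperbolic 3-manifolds}, J. London Math. Soc. 84 (2011).

\bibitem[BMR]{BMR} B. Bowditch, C. Maclachlan and A. Reid, \emph{Arithmetic hyperbolic surface bundles}, Math. Ann. 302 (1995).

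\bibitem[Br]{Br} E. Breuillard, \emph{A height gap theorem for finite subsets of $GL_d(\overline{\Q})$ and nonamenable subgroups}, Ann. of Math. 174 (2011).

\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. 176 (2012).

\bibitem[CG]{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Ca1]{Ca1} R. Canary, \emph{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993).

\bibitem[Ca2]{Ca2} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).

\bibitem[CLM]{CLM} T. Cheetham-West, H. Lee and N. Miller, \emph{Finiteness of closed arithmetic hyperbolic surface bundles}, arXiv:2609.28188.

\bibitem[DMR]{DMR} G. De Philippis, A. Marchese and F. Rindler, \emph{On a conjecture of Cheeger}, arXiv:1607.02554.

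\bibitem[DR]{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem[Do]{Do} J. Dodziuk, \emph{Difference equations, isoperimetric inequality and transience of certain random walks}, Trans. Amer. Math. Soc. 284 (1984).

\bibitem[EM]{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random Walks and Geometry, de Gruyter, 2004.

\bibitem[KS]{KS} G. Kleineidam and J. Souto, \emph{Algebraic convergence of function groups}, Comment. Math. Helv. 77 (2002).

\bibitem[LM]{LM} C. Lecuire and M. Mj, \emph{Horospheres in degenerate 3-manifolds}, with erratum, arXiv:1606.07185.

\bibitem[Li]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem[LS]{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984).

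\bibitem[MR]{MR} C. Maclachlan and A. Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.

\bibitem[MT]{MT} J. Maher and G. Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).

\bibitem[MM]{MM} G. Margulis and A. Mohammadi, \emph{Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[Mc]{Mc} C. McMullen, \emph{Renormalization and 3-Manifolds which Fiber over the Circle}, Princeton University Press, 1996.

\bibitem[MMO1]{MMO1} C. McMullen, A. Mohammadi and H. Oh, \emph{Geodesic planes in hyperbolic 3-manifolds}, Invent. Math. 209 (2017).

\bibitem[MMO2]{MMO2} C. McMullen, A. Mohammadi and H. Oh, \emph{Geodesic planes in the convex core of an acylindrical 3-manifold}, Duke Math. J. 171 (2022).

\bibitem[Mi]{Mi} N. Miller, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds}, arXiv:2610.23594.

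\bibitem[Mj]{Mj} M. Mj, \emph{Cannon--Thurston maps for Kleinian groups}, Forum Math. Pi 5 (2017).

\bibitem[Ot]{Ot} J.-P. Otal, \emph{Courants g\'eod\'esiques et produits libres}, Th\`ese d'\'Etat, Orsay, 1988.

\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Sc]{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem[SS]{SS} P. Scott and G. Swarup, \emph{Geometric finiteness of certain Kleinian groups}, Proc. Amer. Math. Soc. 109 (1990).

\bibitem[Sh]{Sh} N. Shah, \emph{Closures of totally geodesic immersions in manifolds of constant negative curvature}, in Group Theory from a Geometrical Viewpoint, World Scientific, 1991.

\bibitem[Su]{Su} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, in Riemann Surfaces and Related Topics, Princeton University Press, 1981.

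\end{thebibliography}

\section{Appendix: Estimates for the random walk}
We prove Lemma \ref{walk}. All constants are independent of $P$ and $n$.

\medskip
\noindent{\bf Linear progress:} The Markov operator of the walk on $\ell^2(V(P))$ is symmetric, and the walk stays in place with probability at least $1/|F|$. By Lemma \ref{isop} and the Cheeger inequality \cite{Do}, its norm is at most some $\theta<1$. So $\Pr[\ga_j=\ga]\leq\theta^j$ for every $\ga$. A ball of radius $s$ contains $O(e^{2s})$ orbit points. Hence there is $c_1>0$ such that
\[
\Pr[\,d_i<c_1i\text{ for some }i\geq j\,]\leq Ce^{-c_1j}.
\]
The directions of $\ga_io$ and $\ga_{i+1}o$ differ by $O(e^{-d_i})$. Summing over $i\geq j$ proves (2).

\medskip
\noindent{\bf Regularity of the limit point:} Put $\eps=e^{-s}$ with $s$ large. Outside an event whose probability is exponentially small in $s$, we have $d_i\geq c_1i$ for all $i\geq s/R-1$. Let $j$ be the last time with $d_j\leq s$, so that $j\geq s/R-1$. For $i\geq j$ we have $d_i\geq\max(s-R,c_1i)$, and therefore $|z_{\ga_jo}-z|=O(se^{-s})$.

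If $|z-z'|<\eps$, then $\ga_jo$ lies within $2\log s+O(1)$ of the point at distance $s$ along $[o,z')$. There are $O(s^4)$ such orbit points. Each is visited at some time $j\geq s/R-1$ with probability $O(\theta^{s/R})$. This proves (3).

\medskip
\noindent{\bf Progress away from any point:} The law of cosines gives
\[
d(p,\ga_jo)\geq d(p,o)+d_j+2\log|z_p-z_{\ga_jo}|-C .
\]
By (2) and (3), outside an event of exponentially small probability we have $d_j\geq c_1j$ and $|z_p-z_{\ga_jo}|\geq e^{-c_1j/4}$. This proves (1).

\medskip
\noindent{\bf Transversality:} If $P$ and $P+w$ lie in $\PP$, then $2\langle P,w\rangle=-\langle w,w\rangle$. So for $P\in W$ and small $w$, the component of $w$ in $P^\perp$ has norm at least $\|w\|/2$. The vectors $\hat z$ with $z\in\partial P$ span $P^\perp$, and the form is uniformly nondegenerate there. Hence $\langle w,\hat z\rangle/\|w\|$ is a trigonometric polynomial of degree at most one on $\partial P$, whose largest coefficient is bounded below. The set where its modulus is less than $\eps$ is covered by two arcs of length $O(\sqrt\eps)$. Now (4) follows from (3), after decreasing $c$. \qed

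\end{document}
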